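\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{qu}[thm]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\DeclareMathOperator{\SFib}{SFib}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sign}{sign}

\title{Surface bundles with hyperbolic fundamental group and many fiberings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a closed 4-manifold $E$ with word hyperbolic fundamental group such that, for every $n$, an $n$-fold cyclic cover of $E$ is a surface bundle over a surface in at least $2^n$ inequivalent ways. In particular, the surface-fibering number is unbounded among atoroidal surface bundles. The manifold $E$ is a branched cover of Salter's example with four fiberings, and it can be chosen to have nonzero signature.
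\end{abstract}
\maketitle

\section{Introduction}

Let $E$ be a closed 4-manifold. Following Chen \cite{Chen}, we write $\SFib(E)$ for the number of surface bundle structures $F\to E\to B$ with $F$ and $B$ of genus greater than $1$. Two structures are counted as one if their fibers give the same subgroup of $\pi_1(E)$.

In dimension 3, having many fiberings is compatible with negative curvature. By Thurston \cite{ThNorm}, a fibered 3-manifold with $b_1>1$ has infinitely many fiberings. By Agol \cite{Agol}, every closed hyperbolic 3-manifold has a finite cover of this kind.

In dimension 4, Johnson \cite{Johnson} proved that $\SFib(E)$ is finite. The bundles of Atiyah \cite{Atiyah} and Kodaira \cite{Kodaira} have two evident fiberings. Salter \cite{Salter} found the first examples with more than two, and he showed that $\SFib(E)$ can be exponentially large in $\chi(E)$. Chen \cite{Chen} computed $\SFib=2$ for the Atiyah--Kodaira manifold and $\SFib=4$ for Salter's basic example $M_S$. All of these manifolds have $\Z^2$ in their fundamental groups. In Salter's examples the tori are built into the mechanism: the manifold is cut along circle bundles over surfaces, and one of two projections is chosen on each piece.

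It is therefore natural to ask whether a 4-manifold with many fiberings must be toroidal. Atoroidal bundles are hard to find even with one fibering. The first ones are due to Kent and Leininger \cite{KL}. Farb and Mosher \cite{FMo} asked whether a surface bundle over a surface can have word hyperbolic fundamental group. This is listed as open in the recent paper of Dowdall, Durham, Leininger, Russell and Sisto \cite{DDLRS}, which gives hierarchically hyperbolic examples. Our main theorem says that Salter's exponential growth occurs among the covers of a single bundle with word hyperbolic fundamental group.

\begin{thm}[\bf Exponentially many fiberings]\label{main}
There is a closed, oriented, smooth 4-manifold $E$ of nonzero signature such that $\pi_1(E)$ is word hyperbolic and, for every $n\ge1$, some $n$-fold cyclic cover $E_n$ of $E$ satisfies
\[
\SFib(E_n)\ge 2^n.
\]
The fiber groups of the $2^n$ fiberings are pairwise noncommensurable in $\pi_1(E_n)$.
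\end{thm}

So $E$, like a closed hyperbolic 3-manifold, has infinitely many commensurability classes of virtual fibers. Arbitrarily many of the fiberings can also be told apart up to fiberwise diffeomorphism.

\begin{cor}[\bf Fibers of different genus]\label{genus}
For every $N$, some finite cover of $E$ has $N$ fiberings whose fibers have pairwise different genus.
\end{cor}

The manifold $E$ is a branched cover of $M_S$, where $M_S$ is the section sum of two copies of $S\times S$ and $S$ has genus $2$. Hyperbolicity comes from the next theorem, whose proof uses no earlier example of an atoroidal bundle.

\begin{thm}[\bf A convex cocompact monodromy]\label{cc}
There is a $16$-fold cover $M'$ of $M_S$, which is a bundle $Q'\to M'\to S$, and a multisection meeting $Q'$ in a finite set $P$, such that the monodromy
\[
\rho:\pi_1(S)\to\Mod(Q',P)
\]
is injective with convex cocompact image. Here $Q'$ has genus $49$ and $|P|=85$.
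\end{thm}

The choice of a projection on each piece is Salter's idea, and branching along graphs in a product is that of Atiyah and Kodaira. Branching along a locus that meets every flat was used by Brady \cite{Brady} to produce hyperbolic groups. Graphs of maps without fixed points, and the passage from a punctured fiber to a closed one, also appear in \cite{KL}.

The new difficulty is that the branch surface has two jobs. It must cut through Salter's circle bundles in order to destroy their tori, and it must stay transverse to the fibers when the projection on one side is changed. We arrange that it runs from a circle bundle into the piece where the projection changes only along annuli that are vertical for both projections. Such an annulus can be tilted to suit either one. To prove Theorem \ref{cc}, we show that the branch surface meets every torus, and we then bound word length from below by hyperbolic volume.

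We give only a lower bound for $\SFib(E_n)$, and we do not construct a Riemannian metric of negative curvature on $E$. This leaves the following question.

\begin{qu}[\bf All virtual fiberings]
Does every fibering of a finite cover of $E$ come from a choice of one of the two projections on each piece?
\end{qu}

\section{Equivalent fiberings and a criterion for hyperbolicity}

In this section we fix terminology and explain how Theorem \ref{cc} produces hyperbolic groups. Base points are suppressed.

\begin{defn}[\bf Equivalent fiberings]
A \emph{fibering} of $E$ is a smooth bundle $F\to E\to B$, where $F$ and $B$ are closed, connected, oriented surfaces of genus greater than $1$. Its \emph{fiber group} is $\pi_1(F)\lhd\pi_1(E)$. Two fiberings are \emph{equivalent} if they have the same fiber group. A \emph{multisection} is a closed embedded surface on which the projection is a local diffeomorphism.
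\end{defn}

A subgroup of a mapping class group is \emph{convex cocompact} if it has a quasiconvex orbit in Teichm\"uller space \cite{FMo}. We will use two characterizations.

\begin{thm}\label{known}
Let $F$ be an oriented surface of finite type with $\chi(F)<0$, and let $\Gamma<\Mod(F)$.
\begin{enumerate}
\item {\normalfont(Bestvina--Bromberg--Kent--Leininger \cite{BBKL})} $\Gamma$ is convex cocompact if and only if it is finitely generated, undistorted, and all its elements of infinite order are pseudo-Anosov.
\item {\normalfont(Farb--Mosher \cite{FMo}, Hamenst\"adt \cite{Ham}; see also \cite{MjS})} If $F$ is closed, then $\Gamma$ is convex cocompact if and only if the associated extension of $\Gamma$ by $\pi_1(F)$ is word hyperbolic.
\end{enumerate}
\end{thm}

\begin{lem}[\bf Branched covers]\label{branch}
Let $Q\to M\xrightarrow{p}S$ be a fibering, let $\Sigma$ be a multisection with components $\Sigma_k$, and let $P=Q\cap\Sigma$. Choose integers $m_k\ge2$.
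\begin{enumerate}
\item There is a connected finite branched cover $\pi:E\to M$ with branch locus $\Sigma$ and with local degree $m_k$ at every point over $\Sigma_k$.
\item Let $q:M\to S$ be any submersion that is a local diffeomorphism on $\Sigma$. Then $E$ has a fibering with fiber group $\ker(q\pi)_*$.
\item If the monodromy $\pi_1(S)\to\Mod(Q,P)$ is injective with convex cocompact image, then $\pi_1(E)$ is word hyperbolic.
\item $3\sign(E)=\deg(\pi)\big(3\sign(M)-\sum_k(1-m_k^{-2})[\Sigma_k]^2\big)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Kill the $m_k$-th power of the meridian of $\Sigma_k$ in $\pi_1(M-\Sigma)$, for each $k$. The quotient is an extension of $\pi_1(S)$ by a cocompact Fuchsian group $\Phi$ in which these meridians have order $m_k$. Since $\Phi$ has trivial center, the quotient embeds in $\operatorname{Aut}(\Phi)\times\pi_1(S)$, which is residually finite \cite{Baumslag}. Take a finite quotient in which the meridians keep their orders, and complete the corresponding cover over $\Sigma$.

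(2) At a point over $\Sigma$, the image of $d\pi$ is the tangent plane of $\Sigma$. So $q\pi$ is a submersion. The space of components of its fibers is a finite cover of $S$, and $E$ is a bundle over it. The fiber has genus greater than $1$ because $\chi(E)>0$.

(3) Let $F\to E\to S'$ be the fibering obtained from $p$. The map $F\to Q$ is ramified at every point over $P$. Hence quadratic differentials with simple poles at $P$ lift to holomorphic ones, and Teichm\"uller maps lift to Teichm\"uller maps. We obtain a $\pi_1(S')$-equivariant isometric embedding of the Teichm\"uller space of $(Q,P)$ in that of $F$, which takes geodesics to geodesics. So $\pi_1(S')$ acts properly on the latter space with a quasiconvex orbit. The monodromy of $E$ is therefore injective and convex cocompact, and Theorem \ref{known}(2) applies.

(4) If $e$ is the vertical Euler class of $M$, then that of $E$ is $\pi^*\big(e-\sum(1-m_k^{-1})[\Sigma_k]\big)$. Now use $e^2=3\sign$ and $e\cdot[\Sigma_k]=[\Sigma_k]^2$.
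\end{proof}

\section{Geodesics on the Bolza surface}

In this section we collect the facts about curves on which the construction depends.

\subsection{Six curves and four isometries}
Let $S$ be the double cover of the unit sphere branched at the vertices $\pm e_1,\pm e_2,\pm e_3$ of the octahedron, with its hyperbolic metric. We identify these vertices with the Weierstrass points. Angles at these points are half of the corresponding angles on the sphere. Each symmetry of the octahedron has two lifts. They are isometries, and they differ by the hyperelliptic involution $\iota$.

Put
\[
(v_1,\dots,v_6)=(e_1,e_2,e_3,-e_1,-e_2,-e_3).
\]
For $j\in\Z/6$, let $c_j$ be the simple closed geodesic over the edge $v_jv_{j+1}$. Consecutive curves meet once, at angle $\pi/4$, and the other pairs are disjoint. The six curves fill $S$. The \emph{color} of $c_j$ is $j$ mod $3$, and we set $C_i=c_i\cup c_{i+3}$.

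The two edges of color $i$ are opposite edges in one coordinate plane. Let $\sigma_i$ be the lift of the reflection in that plane whose fixed set is $C_i$. Let $h$ be the lift of order $6$ of the rotation $v_j\mapsto v_{j+2}$. Let $\tau_i$ be the product of the left Dehn twists about $c_i$ and $c_{i+3}$.

We say that two geodesics \emph{cross} if they meet transversely somewhere. The following facts can be read off from the octahedron.
\begin{itemize}
\item[(F1)] For $i\ne k$, the fixed points of $\sigma_i\sigma_k$ are the two points of $C_i\cap C_k$, and $\sigma_i\sigma_k$ rotates by $\pm\pi/2$ about them. So $(\sigma_i\sigma_k)^2=\iota$.
\item[(F2)] If $c_j$ does not have color $i$, then $\sigma_i(c_j)$ crosses $c_{j+3}$, and it meets $c_j$ only at a point of $C_i$.
\item[(F3)] We have $h(c_j)=c_{j+2}$, and $h$ commutes with no $\sigma_i$. The map $h$ has no fixed point, since it swaps the two points over each pole of the rotation. The map $h^{-1}\sigma_i$ has no fixed point, since it covers a linear map whose cube is $-I$.
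\end{itemize}

A nonseparating simple closed geodesic passes through exactly two Weierstrass points. A separating one has three of them on each side \cite{HS}. The mod $2$ intersection number of two nonseparating ones is the parity of the number of Weierstrass points they share. Put
\[
V=H_1(S;\Z/2),\qquad \Pi_i=\langle[c_i],[c_{i+3}]\rangle\subset V.
\]
The three planes $\Pi_i$ are isotropic and pairwise complementary.

\subsection{Pairs of disjoint geodesics}
A closed geodesic may cover its image several times, and we call it \emph{simple} if its image is embedded. Let $R(\gamma)$ be the subsurface filled by $\gamma$. A geodesic that crosses a closed geodesic of $R(\gamma)$ must cross $\gamma$.

\begin{lem}\label{pairs}
Let $\gamma$ and $\delta$ be disjoint closed geodesics.
\begin{enumerate}
\item Suppose that $\delta$ crosses none of $\sigma_1\gamma,\sigma_2\gamma,\sigma_3\gamma$. Then $\gamma$ and $\delta$ are simple and nonseparating, and some $c_j$ has odd intersection number with the images of both.
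\item Suppose that no $c_j$ crosses both $\gamma$ and $\delta$. Then their images are $c_j$ and $c_{j+3}$ for some $j$.
\end{enumerate}
\end{lem}

\begin{proof}
Both hypotheses are symmetric in $\gamma$ and $\delta$. Let $\gamma_0$ and $\delta_0$ be simple closed geodesics in $R(\gamma)$ and $R(\delta)$, possibly boundary curves. They do not cross, and they inherit the hypothesis.

(1) By (F1), the involutions $\sigma_i$ anticommute on $H_1(S;\Q)$. So $(\sum a_i\sigma_i)^2=\sum a_i^2$ for $a_i\in\Q$. It follows that if $\gamma_0$ is nonseparating, then the three classes $[\sigma_i\gamma_0]$ are linearly independent.

Each $\sigma_i\gamma_0$ shares a Weierstrass point with $\gamma_0$. If $\delta_0$ were separating, all three would lie in the same one-holed torus, which is impossible. So it never happens that one of $\gamma_0,\delta_0$ is separating and the other is not.

Suppose that $\delta$ is not simple. Then $R(\delta)$ contains a nonseparating curve. So $\gamma_0$ is nonseparating, and $R(\delta)$ contains no separating curve. Thus $R(\delta)$ is a pair of pants with three nonseparating boundary curves. These span a plane in $H_1(S;\Q)$ that is orthogonal to the three classes $[\sigma_i\gamma_0]$, a contradiction. So $\delta$ is simple, and by symmetry so is $\gamma$. Any two distinct separating geodesics cross, so $\gamma$ and $\delta$ are both nonseparating.

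Next, one of them passes through an antipodal pair $\pm e_k$. Indeed, suppose that $\gamma$ passes through a pair that is not antipodal, say $\{e_1,e_2\}$. The pair of $\delta$ has even intersection with $\{e_1,e_2\}$, $\{-e_1,e_2\}$ and $\{e_1,-e_2\}$, so it is $\{\pm e_3\}$. The curve through $\pm e_k$ has odd intersection with the four $c_j$ through these points. These four span $V$, so one of them has odd intersection with the other curve as well.

(2) One of $\gamma_0,\delta_0$, call it $\eta$, misses at least three of the $c_j$, in the sense that it does not cross them. Call the other one $\eta'$. Up to the combinatorial symmetries of the hexagon there are three cases.
\begin{itemize}
\item If $\eta$ misses $c_1,c_2,c_3$, then $\eta=c_5$.
\item If $\eta$ misses $c_1,c_3,c_5$, then it is one of these.
\item If $\eta$ misses $c_1,c_2,c_4$, then it is $c_4$ or the boundary $s$ of a neighborhood of $c_1\cup c_2$.
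\end{itemize}
The curve $s$ crosses $c_3$ and $c_6$. If $\eta=s$, then $\eta'$ misses $s$, $c_3$ and $c_6$, which is impossible because these curves fill $S$. So $\eta=c_j$ for some $j$. Then $\eta'$ misses $c_{j-1},c_j,c_{j+1}$, and hence $\eta'=c_{j+3}$. Each of $\gamma_0,\delta_0$ thus determines the other, so $R(\gamma)$ and $R(\delta)$ are annuli.
\end{proof}

\subsection{Oblique crossings and invariant geodesics}
A crossing is \emph{oblique} if its angle is not $\pi/2$. The plane of $\sigma_i$ contains two edges of the octahedron that are not in the hexagon. Join the two poles of this plane by a half great circle through the midpoint of such an edge. Its preimage is a simple closed geodesic, and we call it a \emph{diagonal} of color $i$.

The map $\sigma_i$ rotates a diagonal of color $i$ by half of its length. At a pole, the diagonal crosses two of the $c_j$ at opposite angles $\pm\theta$, where $\theta=\pi/8$ or $3\pi/8$.

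\begin{lem}\label{oblique}
Let $\gamma$ be a simple closed geodesic.
\begin{enumerate}
\item If $\gamma$ is nonseparating, it crosses at least two of $C_1,C_2,C_3$ obliquely.
\item If $\gamma$ is separating, it crosses at least one of them obliquely.
\item If $\sigma_i$ preserves $\gamma$ and $\gamma$ does not cross $C_i$, then $\gamma$ is a component of $C_i$ or a diagonal of color $i$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $\gamma$ does not lie over an edge of the octahedron, then at a Weierstrass point it crosses two colors obliquely. If it lies over an edge, it crosses one color at angle $\pi/4$ at each endpoint, and these two colors differ.

(2) If $\gamma$ crosses $C_i$ orthogonally, then $\sigma_i$ preserves each side of $\gamma$. The number of antipodal pairs separated by $\gamma$ is $1$ or $3$. If it is $3$, no $\sigma_i$ preserves the sides, so every crossing is oblique. If it is $1$, let $\sigma_i$ be the reflection that swaps the separated pair. The other two pairs lie on opposite sides of $\gamma$, and $c_i$ joins them. So $\gamma$ crosses $c_i$, and it does so obliquely.

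(3) The surface $S-C_i$ is a four-holed sphere. The map $\sigma_i$ acts on its slopes by an element of $\mathrm{PGL}_2(\Z)$ of determinant $-1$, so it fixes at most two of them. The two diagonals account for these.
\end{proof}

We write $\simeq$ for free homotopy of oriented closed curves.

\begin{lem}\label{twists}
Let $\gamma$ be an oriented closed geodesic, let $i\neq k$, and let $\varepsilon=\pm1$. Each of the following is impossible:
\begin{enumerate}
\item $\sigma_i\gamma\simeq\tau_k^{\varepsilon}\gamma$;
\item $\sigma_i\gamma\simeq\sigma_k\gamma$ and $\tau_i^\varepsilon\gamma\simeq\tau_k^\varepsilon\gamma$;
\item $\sigma_i\gamma\simeq\gamma\simeq h\gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The square of $\sigma_i\tau_k^\varepsilon$ is the product of twists of one sign about $C_k$ and twists of the opposite sign about $\sigma_i(C_k)$. These four curves lie over a coordinate great circle, so they fill $S$. The product is pseudo-Anosov \cite{Penner}, so it fixes no closed curve.

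(2) For some $j$, the multicurve $C_i\cup C_k$ is the disjoint union of $c_j\cup c_{j+1}$ and $c_{j+3}\cup c_{j+4}$. Let $s$ be the geodesic that separates these two sets. The map $\tau_k^{-\varepsilon}\tau_i^\varepsilon$ is pseudo-Anosov on each side of $s$, so $\gamma$ has image $s$. But $\sigma_k\sigma_i$ fixes $v_{j+1}$ and sends $v_j$ to the other side of $s$, so it does not preserve $s$.

(3) The isometries of $\HH^2$ that preserve an oriented line form an abelian group. So $h$ and $\sigma_i$ would commute, contrary to (F3).
\end{proof}

\section{Description of the branch surface}

In this section we construct the cover $M'$ and the branch surface $\Sigma$, and we show that $\Sigma$ is compatible with many fiberings.

\subsection{Seven surfaces in Salter's manifold}
Let $X$ be the compact manifold obtained from $S\times S$ by replacing the diagonal $\Delta$ with the unit tangent bundle $UT(S)$. Near the boundary, the pair $(u,r)\in UT(S)\times[0,\epsilon)$ represents the point $(\exp(-ru),\exp(ru))$. The two coordinates give bundle maps $x,y:X\to S$, which agree on $\partial X$.

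Let $Z$ be a second copy of $X$, and let $J$ be rotation by $\pi/2$ on $UT(S)$. Define
\[
M=X\cup Z,\qquad\text{where $u\in\partial X$ is glued to $Ju\in\partial Z$.}
\]
Since $J$ is isotopic to the identity, $M$ is Salter's manifold $M_S$ in genus $2$. We call the common boundary the \emph{neck}.

We take as collar coordinate the number $s$ with $r=e^{-1/|s|}$. Then any choice of $x$ or $y$ on each piece gives a smooth fibering of $M$ with fiber of genus $4$. We write $p_{xx},p_{yx},p_{xy},p_{yy}$ for these four fiberings, where the first letter is the choice on $X$. We put $p=p_{xx}$ and denote its fiber by $Q$.

Each piece contains two kinds of surfaces with boundary. Both are products in the collar.
\begin{itemize}
\item The \emph{sheet} of color $i$ is the closure of $\operatorname{graph}(\sigma_i)-\Delta$. Its boundary consists of the unit vectors normal to $C_i$.
\item The \emph{lane} over $c_j$ is the closure of $(c_j\times c_j)-\Delta$. It is an annulus, and its boundary consists of the unit vectors tangent to $c_j$. Its \emph{middle circle} is the set where $x$ and $y$ are antipodal on $c_j$.
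\end{itemize}
The rotation $J$ exchanges normal and tangent vectors. So we obtain closed surfaces
\begin{align*}
A_i&=(\text{the sheet of color $i$ in $X$})\cup(\text{the two lanes of color $i$ in $Z$}),\\
B_i&=(\text{the sheet of color $i$ in $Z$})\cup(\text{the two lanes of color $i$ in $X$}),\\
G&=\operatorname{graph}(h)\subset Z.
\end{align*}

These seven surfaces are pairwise disjoint. Away from the neck this follows from (F1)--(F3) and the fact that two of the $c_j$ meet at most once. On the neck it holds because the $c_j$ meet at angle $\pi/4$.

\subsection{The cover $M'$ and the surface $\Sigma$}
Let $M'\to M$ be the regular cover defined by
\[
(p_{yx})_*-p_*:\pi_1(M)\to V.
\]
This homomorphism is trivial on $\pi_1(Z)$, and it is surjective on the fundamental group of $Q\cap X$. So $M'$ consists of a connected $16$-fold cover $X'$ of $X$, together with copies $Z_v$ of $Z$ attached along necks indexed by $v\in V$. The fiber $Q'$ of $p$ on $M'$ is connected, of genus $49$.

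A lane over $c_j$ in $X'$ joins neck $v$ to neck $v+[c_j]$. So the components of the preimage of $B_i$ correspond to the cosets of $\Pi_i$.

\begin{defn}[\bf The branch surface]
The surface $\Sigma\subset M'$ is the union of
\begin{itemize}
\item the full preimage of $A_1\cup A_2\cup A_3$,
\item the components of the preimage of $B_i$ that correspond to cosets other than $\Pi_i$, for $i=1,2,3$,
\item the copy of $G$ in $Z_0$.
\end{itemize}
\end{defn}

Thus $Z_v$ contains the sheet of color $i$ exactly when $v\notin\Pi_i$. For $v\ne0$ it contains at least two sheets. The piece $Z_0$ contains no sheet, and this is what allows us to change the projection there.

\begin{lem}[\bf Tilting]\label{tilt}
Let $M''\to M'$ be a finite cover, and let $\Sigma''$ be the preimage of $\Sigma$. Let $q:M''\to S$ be either $x$ or $y$ on each piece over $Z_0$, and $x$ on all other pieces. Then an arbitrarily small ambient isotopy takes $\Sigma''$ to a surface on which $q$ is a local diffeomorphism.
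\end{lem}

\begin{proof}
The map $q$ is already a local diffeomorphism on $\Sigma''$ away from the lanes. Consider a lane over $c=c_j$, and write $q=(\theta,w)$ near it. Here $\theta$ is the nearest point of $c$, and $w$ is the signed distance to $c$. Whether $q$ is $x$ or $y$ on the lane, $w$ vanishes on it and $\theta$ fibers it by arcs.

The two ends of the lane are attached to sheets, along opposite normal vectors of $c$. Both sheets lie in pieces where $q=x$, so $q$ maps them to opposite sides of $c$. Hence a neighborhood of the lane in $\Sigma''$ has coordinates $(\theta,t)$ in which $\partial w/\partial t\ge0$, with equality only on the lane.

Choose a compactly supported function $\varphi$ on this neighborhood, with $\partial\varphi/\partial t>0$ on the lane and $\varphi=0$ on the middle circle. Since $q$ is a submersion, there is a vector field on $M''$, supported near the lane, which projects to $\varphi\,\partial_w$ along $\Sigma''$ and vanishes on the middle circle. After flowing for time $\eta$, the Jacobian of $q$ on the surface is
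\[
\partial w/\partial t+\eta\,\partial\varphi/\partial t+O(\eta^2).
\]
This is positive for small $\eta>0$.
\end{proof}

We apply the same tilting to $A_i$ and $B_i$ in $M$, with $q=p$, and lift it to $M'$. Then $A_i$, $B_i$ and $G$ become sections of $p$, and the part of $A_i$ or $B_i$ over $c_i$ or $c_{i+3}$ is the middle circle of a lane. The surface $\Sigma$ becomes a multisection that meets $Q'$ in a set $P$ of $48+36+1=85$ points. We let $\rho$ be its monodromy.

Composing a section with another of the four fiberings gives a map $S\to S$. Up to homotopy these maps are as follows.
\begin{equation}\label{table}
\begin{array}{c|ccc}
 & p_{yx} & p_{xy} & p_{yy}\\ \hline
A_i & \sigma_i & \tau_i & \tau_i^{-1}\sigma_i\\
B_i & \tau_i^{-1} & \sigma_i & \tau_i\sigma_i\\
G & \mathrm{id} & h & h
\end{array}
\end{equation}
To see this, let $x$ cross $C_i$ in the normal direction $n$. On the sheet, $y=\sigma_i(x)$ then crosses $C_i$ in the direction $-n$ and reaches the neck at the vector $n$. On the lane, $y$ goes once around the curve. It does so in the direction $Jn$ for $A_i$, and in the direction $J^{-1}n$ for $B_i$.

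\section{The monodromy is purely pseudo-Anosov}

In this section we prove the following.

\begin{prop}\label{pA}
For every nontrivial $\beta\in\pi_1(S)$, the class $\rho(\beta)$ is pseudo-Anosov. In particular, $\rho$ is injective.
\end{prop}

\subsection{The 3-manifold over a closed geodesic}
Let $\gamma:\R/\lambda\Z\to S$ be the unit speed closed geodesic of $\beta$. Let $Y$ and $Y'$ be the pullbacks of $M$ and $M'$ by $\gamma$. Let $L\subset Y'$ be the pullback of the multisection, so that $Y'-L$ is the mapping torus of $\rho(\beta)$.

If $\gamma$ is transverse to $C_i$, then the untilted surfaces of color $i$ are transverse to $Y'$. So after an isotopy of $L$ we may use them in place of the tilted ones, and we will always do so. If $\gamma$ runs along $C_i$, the components of color $i$ are given by middle circles.

Each of the two pieces of $Y$ is $S^1\times S$ blown up along the curve $(t,\gamma(t))$, where the second coordinate is $y$. The common universal cover $\widetilde Y$ of $Y$ and $Y'$ is a tree of \emph{blocks}, glued along \emph{walls}. The walls are the lifts of the neck torus. Each block maps to $\R\times\HH^2$, and its walls map to the disjoint lines
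\[
\{(t,g\tilde\gamma(t)):t\in\R\},\qquad g\in\pi_1(S),
\]
which we call \emph{axes}. A \emph{strand} is a lift to $\widetilde Y$ of a component of $L$.

\begin{lem}\label{strands}
A strand crosses each wall at most once. Its intersection with a block is connected and projects to a geodesic segment or line of $\R\times\HH^2$. A strand of color $i$ crosses walls if and only if $\gamma$ crosses $C_i$.
\end{lem}

\begin{proof}
A sheet contributes arcs $(t,\tilde\sigma_i\tilde\gamma(t))$, which end when $\gamma$ crosses $C_i$. A lane contributes, at each such crossing, a horizontal arc that goes once around $c_j$. The surface $G$ and the middle circles contribute complete geodesics. The two ends of an arc lie on different axes, since two distinct geodesics of $\R\times\HH^2$ meet at most once. So a strand never backtracks in the tree of blocks.
\end{proof}

\subsection{Standard tori}
Suppose first that $\gamma$ is simple. In the fiber of $Y$ over $t$, let $K$ be the graph formed by the neck circle and two \emph{chords}, namely the copies of $\gamma$ in the two pieces.

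We measure angles on the neck circle in $X$, starting from $\gamma'(t)$. The $X$-chord is attached at the angles $0$ and $\pi$, and the $Z$-chord is attached at $\pm\pi/2$. These four points divide the circle into four \emph{quadrants}. As $t$ varies, $K$ sweeps out $K\times S^1\subset Y$. A regular neighborhood $W$ of $K$ in $Q$ is a four-holed sphere.

For general $\gamma$, a \emph{standard torus} in $Y$ is one of the following singular tori.
\begin{itemize}
\item[(a)] A \emph{product torus} $S^1\times\delta$ in one of the two pieces, where $\delta$ is a closed geodesic disjoint from $\gamma$.
\item[(b)] The neck torus, when $\gamma$ is not simple.
\item[(c)] A cyclically reduced closed edge path in $K$, times $S^1$, when $\gamma$ is simple.
\end{itemize}
Their lifts to $\widetilde Y$ are embedded planes, which we call \emph{standard planes}.

\begin{lem}\label{standard}
Suppose that $1\ne w\in\pi_1(Q)$ commutes with $z\in\pi_1(Y)-\pi_1(Q)$. Then $\langle w,z\rangle$ acts cocompactly on a standard plane.

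If $\gamma$ is simple and $z$ is the vertical translation of a lift $\widetilde K\times\R$ of $K\times S^1$, then $w$ preserves this lift.
\end{lem}

\begin{proof}
The monodromy of $Y$ pushes the neck around $\gamma$ in both halves of $Q$. If $\gamma$ is not simple, Kra's theorem \cite{Kra} says that it is pseudo-Anosov on the two punctured copies of $R(\gamma)$. It is the identity outside these and a neighborhood of the neck. If $\gamma$ is simple, it is a product of nonzero powers of the twists about the four boundary curves of $W$, which are pairwise nonisotopic.

The closed curve $w$ is periodic under the monodromy. So it does not cross the canonical reduction system, and it can lie in a pseudo-Anosov piece only as a peripheral curve. Hence the primitive root of $w$ sweeps out a standard torus. The group of this torus is the whole centralizer of $w$, which proves the first statement.

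For the second statement, let $z$ act on the tree dual to $\partial W$. It fixes the vertex of $\widetilde K$ and all its neighbors. It acts on the surface group of each neighbor as conjugation by a nontrivial boundary element, so it fixes no other edge at that neighbor. Thus its fixed set is a star, and $w$ preserves the center of this star.
\end{proof}

We say that a strand \emph{pierces} a plane or a strip in $\widetilde Y$ if it meets it in exactly one point, which is interior, and crosses it there.

\begin{lem}\label{pierce}
\mbox{}
\begin{enumerate}
\item Let $T\subset Y'-L$ be a torus that is $\pi_1$-injective in $Y'$. Then no plane on which $\pi_1(T)$ acts cocompactly is pierced.
\item Let $U\subset Y'$ be a $\pi_1$-injective solid torus with $\partial U\cap L=\emptyset$, and let $z$ generate $\pi_1(U)$. Consider two $z$-invariant strands in the $z$-invariant lift of $U$. Then no $z$-invariant strip bounded by them is pierced.
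\end{enumerate}
\end{lem}

\begin{proof}
Pass to the quotient of $\widetilde Y$ by $\pi_1(T)$ or by $\langle z\rangle$. A piercing strand has trivial stabilizer in this group. So it descends to a properly embedded line, which crosses the quotient torus or annulus exactly once.

In (1), this torus is homologous to the lift of $T$, which the line misses. In (2), the quotient space has $H_2=0$, so the annulus is homologous rel boundary to a singular annulus in the lift of $U$. The line misses this solid torus, since it is noncompact and avoids its boundary. In both cases the mod $2$ intersection numbers disagree.
\end{proof}

\subsection{Every standard plane is pierced}

\begin{lem}\label{product}
Every standard plane of type {\normalfont(a)} or {\normalfont(b)} is pierced.
\end{lem}

\begin{proof}
The geodesic $\gamma$ crosses some $C_i$. So every wall is crossed by a strand of $A_i$, and by Lemma \ref{strands} it is pierced.

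A plane of type (a) lies in a single block, over a flat $\R\times\tilde\delta$. By Lemma \ref{strands}, any strand that meets it transversely pierces it. So it suffices to find a transverse intersection of $L$ with the corresponding torus in $Y'$.

Suppose the torus lies over $X'$. If some $\sigma_i\gamma$ crosses $\delta$, then a lift of $A_i$ gives the intersection. Otherwise Lemma \ref{pairs}(1) provides a curve $c_j$ that crosses $\gamma$ and has odd intersection with the simple curve $\delta$. Let $i$ be its color. A lane of $B_i$ then crosses the torus in $Y$. Since $\Pi_i$ is isotropic, $[\delta]\notin\Pi_i$. So the torus in $Y'$ crosses at least two components of the preimage of $B_i$, and only one component was left out of $\Sigma$.

Suppose the torus lies over $Z_v$. If some $c_j$ crosses both $\gamma$ and $\delta$, then the lane over $c_j$ gives the intersection. Otherwise Lemma \ref{pairs}(2) says that $\gamma$ runs along some $c_j$ and that $\delta=c_{j+3}$. If $v\ne0$, then $Z_v$ contains a sheet whose color differs from that of $c_j$, and we use (F2). If $v=0$, we use $G$, since $h(c_j)=c_{j+2}$ crosses $c_{j+3}$.
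\end{proof}

Now let $\gamma$ be simple, and let $[\gamma]\in V$ be the class of its image. Let $K'\subset Q'$ be the preimage of $K$. If $\gamma$ is separating, each component of $K'$ is a copy of $K$. Otherwise a component consists of two neck circles $v$ and $v+[\gamma]$, two $X$-chords joining them, and one $Z$-chord at each of them.

We call an edge of $K'$ \emph{blocked} in either of two situations.
\begin{itemize}
\item It is a quadrant, and $L$ passes through its interior at a time when $\gamma$ crosses $C_i$ obliquely, along a component of color $i$.
\item It is a chord, and a lane arc of $L$ crosses its interior transversely.
\end{itemize}

\begin{lem}\label{blocked}
Let $\gamma$ be simple.
\begin{enumerate}
\item If a reduced path in $\widetilde K$ runs over a lift of a blocked edge, then its product with $\R$ is pierced.
\item The unblocked edges of $K'$ form a forest. So every standard plane of type {\normalfont(c)} is pierced.
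\item If $\gamma$ is nonseparating, then all four quadrants are blocked at every neck $v\ne0$. If $\gamma$ is a diagonal, this also holds for $v=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) In each block that it meets, $\widetilde K\times\R$ lies over a single flat $\R\times g\tilde\gamma$. Take a strand through the blocked edge. Its one or two geodesic arcs through the intersection point are transverse to the corresponding flats; for a sheet arc, this is because the crossing is oblique. So these arcs do not meet the flats again, and their far ends lie on walls that are disjoint from $\widetilde K\times\R$. By Lemma \ref{strands}, the strand never comes back.

(3) Consider an oblique crossing with $C_i$, at which the normal of $C_i$ makes angle $\theta$ with $\gamma'$. Then $\theta\notin\frac\pi2\Z$. The lifts of $A_i$ pass through every neck at the angles $\theta$ and $\theta+\pi$, so they block two opposite quadrants. If $v\notin\Pi_i$, a lift of $B_i$ passes through neck $v$ at the angles $\theta\pm\pi/2$, and it blocks the other two.

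By Lemma \ref{oblique}(1), two colors are crossed obliquely. For $v\ne0$, at least one of these colors has $v\notin\Pi_i$. A diagonal has two oblique crossings at opposite angles, so the lifts of the $A_i$ alone block all four quadrants.

(2) By Lemma \ref{oblique}, two opposite quadrants are blocked at every neck.

Suppose $\gamma$ is separating. It crosses some $c_j$, and hence crosses it in at least two points. The lane at one of these crossings passes through the other point, so it blocks the $Z$-chord. What remains of each component of $K'$ lies in an arc.

Suppose $\gamma$ is nonseparating. By (3), a component that does not contain neck $0$ is reduced to disjoint chords. In the component with necks $0$ and $[\gamma]$, what remains lies in two disjoint arcs. One is the $Z$-chord at $[\gamma]$. The other consists of the two $X$-chords, two opposite quadrants at $0$, and the $Z$-chord at $0$.
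\end{proof}

\subsection{\boldmath No two components of $L$ are parallel}

\begin{lem}\label{parallel}
Suppose that $\rho(\beta)$ fixes every point of $P$. Then it preserves no disc in $Q'$ that contains two or more points of $P$.
\end{lem}

\begin{proof}
Such a disc sweeps out a solid torus $U$, which contains distinct components $s,s'$ of $L$. Let $z$ generate $\pi_1(U)$, and let $\tilde s,\tilde s'$ be the $z$-invariant strands over $s,s'$ in the $z$-invariant lift of $U$. The loops $s$ and $s'$ are freely homotopic, and so are their images under the maps in \eqref{table}. We will use three observations.
\begin{itemize}
\item If $z$ preserves a wall, then all of these images are homotopic to $\gamma$.
\item If $z$ preserves two different blocks, then it preserves every wall between them.
\item Suppose $s$ and $s'$ lie over the same section of $M$. Then $\tilde s'=w\tilde s$ for some $1\ne w\in\pi_1(Q)$, and $w$ commutes with $z$. Indeed, $z$ and $wzw^{-1}$ both preserve $\tilde s'$ and have the same image in $\pi_1(S^1)$.
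\end{itemize}

\smallskip\noindent
{\bf Step 1: Neither component lies over $G$.}
Suppose that $s$ does. Then $z$ preserves a block, and $s'$ lies over some $A_i$ or $B_i$. By Lemma \ref{strands}, $\gamma$ does not cross $C_i$, so $\tau_i\gamma\simeq\gamma$.

For $A_i$, table \eqref{table} gives $\sigma_i\gamma\simeq\gamma\simeq h\gamma$. For $B_i$, it gives $\sigma_i\gamma\simeq h\gamma$. In that case $s'$ lies outside the piece over $Z_0$, so $z$ preserves a wall and $h\gamma\simeq\gamma$. Both cases contradict Lemma \ref{twists}(3).

\smallskip\noindent
{\bf Step 2: The two components have the same color $i$.}
This follows from \eqref{table} and parts (1) and (2) of Lemma \ref{twists}.

\smallskip\noindent
{\bf Step 3: The geodesic $\gamma$ does not cross $C_i$.}
If one component lies over $A_i$ and the other over $B_i$, the last column of \eqref{table} shows that $\tau_i^2$ fixes $\sigma_i\gamma$. So $\gamma$ does not cross $C_i$.

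Otherwise $z$ commutes with $w$, and so it preserves a standard plane. Suppose that $\gamma$ crosses $C_i$. Then $z$ translates along the line that $\tilde s$ traces in the tree of blocks, so the plane meets every wall that $\tilde s$ crosses. The plane is therefore of type (c), and both ends of a lane arc of $\tilde s$ lie over the same flat $\R\times g\tilde\gamma$. This is impossible, because the lane arc is transverse to that flat.

\smallskip\noindent
{\bf Step 4: We have $\sigma_i\gamma\simeq\gamma$.}
Suppose not. Then $z$ preserves no wall, so $\tilde s$ and $\tilde s'$ lie in the same block. Each $Z_v$ contains at most one component over $B_i$. Hence both components lie over $A_i$, in the piece over $X'$, and $\tilde s'=w\tilde s$.

Let $w'$ be any nontrivial element of $\pi_1(Q)$ that commutes with $z$. The standard plane of $\langle w',z\rangle$ is not a wall. It is not of type (c) either. For then $\sigma_i$ would reverse the simple geodesic $\gamma$, and $\gamma$ would cross $C_i$. So it comes from a product torus $S^1\times\delta$ in the block of $\tilde s$, where $\delta$ is the image of $\sigma_i\gamma$. In particular, $y_*(w')$ is a nontrivial translation along the axis $\tilde\delta$ of $y_*(z)$.

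It follows that the centralizer of $z$ in $\pi_1(Q)$ embeds in the stabilizer of $\tilde\delta$. So it is generated by the loop $\delta$ of the product plane through $\tilde s$. Thus $\tilde s'$ lies in this plane, and the strip between $\tilde s$ and $\tilde s'$ covers the whole product torus in $Y$.

The geodesics $\gamma$ and $\delta$ are disjoint and nonperipheral in the four-holed sphere $S-C_i$, so they are not simple. By Lemma \ref{pairs}(1), some $\sigma_k\gamma$ crosses $\delta$. A strand of $A_k$ then pierces the strip, contrary to Lemma \ref{pierce}(2).

\smallskip\noindent
{\bf Step 5: The geodesic $\gamma$ is simple.}
Suppose not. If $s$ and $s'$ lie over different sections, they lie in different pieces, so $z$ preserves a wall. If they lie over the same section, $z$ preserves a standard plane. By Step 4 this plane is not of type (a), so again $z$ preserves a wall. Hence $s$ can be homotoped into the neck within its piece.

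Let $\lambda_0$ be the primitive length of $\gamma$. By Steps 3 and 4, $\sigma_i\gamma(t)=\gamma(t+\lambda_0/2)$. The homotopy therefore gives a singular strip in $\R\times\HH^2$ between the axis $(t,\tilde\gamma(t))$ and a line $(t,\tilde\gamma(t+a))$, where $a\in\lambda_0/2+\lambda_0\Z$. The interior of this strip misses all axes.

Choose a double point $\gamma(t_1)=\gamma(t_2)$. Since $\sigma_i$ has no fixed point on $\gamma$, we can arrange that $0<t_2-t_1<\lambda_0/2$. Consider the flat strip with the same boundary. If $a>0$, an axis pierces it at $(t_1,\tilde\gamma(t_2))$. If $a<0$, an axis pierces it at $(t_2,\tilde\gamma(t_1))$. In the quotient of $\R\times\HH^2$ by $z$, this contradicts the invariance of mod $2$ intersection numbers, as in Lemma \ref{pierce}(2).

\smallskip\noindent
{\bf Step 6: The remaining geodesics.}
By Lemma \ref{oblique}(3), $\gamma$ runs along a component of $C_i$ or along a diagonal of color $i$. In the first case, the loop of $A_i$ in $Y$ is the midpoint of the $Z$-chord times $S^1$, and the loop of $B_i$ is the midpoint of the $X$-chord times $S^1$. In the second case the two chords are exchanged.

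By the second part of Lemma \ref{standard}, $\tilde s$ and $\tilde s'$ lie in the same lift $\widetilde K\times\R$. So they bound the product with $\R$ of a reduced path, whose ends lie over the midpoints of two different chords of $K'$.

This path runs over a quadrant. By Lemma \ref{blocked}(3) that quadrant is blocked, unless $\gamma$ runs along a component $c_j$ of $C_i$ and we are in the component of $K'$ with necks $0$ and $[c_j]$. Both of these necks lie in $\Pi_i$, so this component contains no point of $P$ over $B_i$. The path then joins the two $Z$-chords, so it runs over a quadrant of neck $[c_j]$, which is blocked.

In every case the strip is pierced by Lemma \ref{blocked}(1). This contradicts Lemma \ref{pierce}(2).
\end{proof}

\subsection{Finishing the proof of Proposition \ref{pA}}

\begin{proof}[Proof of Proposition \ref{pA}]
Suppose that $\rho(\beta)$ is not pseudo-Anosov. After replacing $\beta$ by a power, we may assume that $\rho(\beta)$ fixes $P$ pointwise and fixes an oriented, essential, nonperipheral simple closed curve $\alpha\subset Q'-P$.

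By Lemma \ref{parallel}, $\alpha$ does not bound a disc in $Q'$. So it sweeps out a torus $T\subset Y'-L$ that is $\pi_1$-injective in $Y'$. By Lemma \ref{standard}, $\pi_1(T)$ acts cocompactly on a standard plane. This plane is pierced, by Lemmas \ref{product} and \ref{blocked}. That contradicts Lemma \ref{pierce}(1).
\end{proof}

\section{The proof of Theorem \ref{cc}}

In this section we show that $\rho$ is a quasi-isometric embedding. Write $\|N\|$ for the simplicial volume of a 3-manifold $N$, and $v_3$ for the volume of the regular ideal tetrahedron. We use the following results.
\begin{itemize}
\item[(V1)] The mapping torus of a pseudo-Anosov class $\phi$ is hyperbolic \cite{ThFib}. Its volume is at most a constant times the word length $|\phi|$, with the constant depending only on the surface and the generating set \cite{Brock}.
\item[(V2)] Let $N$ be a hyperbolic 3-manifold of finite volume and $F\subset N$ an essential surface. Let $D$ be obtained by cutting $N$ along $F$ and doubling along the copies of $F$. Then $\vol(N)\ge\frac12v_3\|D\|$ \cite[Theorem 9.1]{AST}.
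\item[(V3)] Dehn filling does not increase simplicial volume \cite[Section 6.5]{ThNotes}.
\item[(V4)] For an irreducible 3-manifold with incompressible torus boundary, $v_3\|N\|$ is the total volume of its hyperbolic pieces \cite{Soma}. A hyperbolic 3-manifold with $k$ cusps has volume at least $kv_3$ \cite{Adams}.
\end{itemize}

\subsection{Drilling curves out of fibers}

\begin{lem}\label{drill}
Consider a bundle over the circle whose fiber is a closed oriented surface of genus greater than $1$. Let $\alpha_1,\dots,\alpha_k$, with $k\ge2$, be nonseparating simple closed curves in distinct fibers, listed in cyclic order. Suppose that each $\alpha_m$, transported to the fiber of $\alpha_{m+1}$, intersects $\alpha_{m+1}$ essentially. Then the exterior $N$ of $\bigcup\alpha_m$ satisfies $\|N\|\ge k$.
\end{lem}

\begin{proof}
Cut $N$ along the complements of the $\alpha_m$ in their fibers. This presents $N$ as a graph of aspherical spaces with injective edge maps, whose vertex groups are copies of the fiber group. In particular $N$ is irreducible.

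The boundary torus $T_m$ around $\alpha_m$ is incompressible. Its group acts cocompactly on a line $\ell$ of the Bass--Serre tree, and the pointwise stabilizer of $\ell$ is $\langle\alpha_m\rangle$.

Let $1\ne g\in\pi_1(T_m)$. If $g$ translates $\ell$, then $\ell$ is its axis. Otherwise $g$ is a power of $\alpha_m$, and we claim that its fixed set is $\ell$. At a vertex of $\ell$, it fixes exactly two edges at the level of $\alpha_m$, one on each side of its axis in $\HH^2$. It fixes no edge at the neighboring level, because $\alpha_m$ intersects $\alpha_{m\pm1}$ essentially. This proves the claim.

In both cases the centralizer of $g$ preserves $\ell$, so it is virtually $\Z^2$. Hence $T_m$ does not lie in a Seifert piece of $N$, where the regular fiber would have a larger centralizer. So all $k$ boundary tori are cusps of hyperbolic pieces, and (V4) applies.
\end{proof}

\subsection{A lower bound for volume}

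\begin{lem}\label{volume}
If $\gamma$ crosses $c_j$ a total of $n\ge4$ times, then $\vol(Y'-L)\ge\frac12v_3\lfloor n/2\rfloor$.
\end{lem}

\begin{proof}
The manifold $Y'-L$ is hyperbolic by Proposition \ref{pA} and (V1). Let $F$ be the torus of neck $0$, with its points of $L$ removed.

We first check that $F$ is incompressible. A disc with boundary on $F$ lifts to $\widetilde Y$, where it forms a sphere together with a disc $D'$ in a wall. A strand that entered this sphere through $D'$ would have to leave it through $D'$, contrary to Lemma \ref{strands}. So $D'$ contains no puncture. Since $F$ is a punctured torus, it follows that $F$ is essential.

One component of the double in (V2) is the double of the piece over $Z_0$. This is a link complement in a closed 3-manifold, which fibers over the circle with fiber of genus $4$. Each crossing of $\gamma$ with $c_j$ gives a lane arc in a fiber, and the double of this arc is a component of the link. We keep these components for the crossings numbered $2,4,\dots,2\lfloor n/2\rfloor$, and we fill in all the others. By (V2), (V3) and Lemma \ref{drill}, it remains to show that consecutive curves among those we kept intersect essentially.

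Let $a$ and $a'$ be the corresponding arcs, transported to one fiber. Collapsing the neck circle to a point turns them into based loops in $S$. These represent the primitive translations along two lifts $\ell,\ell'$ of $c_j$ that cross $\tilde\gamma$. By our choice of crossings, a third lift of $c_j$ separates $\ell$ from $\ell'$.

Suppose the doubles of $a$ and $a'$ could be made disjoint. Taking geodesic representatives in a symmetric metric, we see that $a$ and $a'$ could be made disjoint. We would then have two simple loops, both freely homotopic to $c_j^{\pm1}$, that meet only at the base point. Their algebraic intersection number is zero, so they do not cross there.

It follows that, in the tree dual to $c_j$, the translation along $\ell'$ fixes an endpoint of the edge $\ell$. But that translation fixes only the edge $\ell'$ and its endpoints. So the edges $\ell$ and $\ell'$ share a vertex, and no third lift separates them. This is a contradiction.
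\end{proof}

\subsection{Finishing the proof of Theorem \ref{cc}}

\begin{proof}[Proof of Theorem \ref{cc}]
Since the $c_j$ fill $S$, there is a constant $\lambda_1$ such that every geodesic segment of length $\lambda_1$ crosses one of them. Let $\lambda(\beta)$ be the length of the closed geodesic of $\beta$. This geodesic crosses some $c_j$ at least $\lambda(\beta)/(6\lambda_1)-1$ times. By Lemma \ref{volume} and (V1), there are constants $a,b>0$ such that
\[
|\rho(\beta)|\ge a\lambda(\beta)-b\qquad\text{for all }\beta\in\pi_1(S).
\]

By \cite{DGLM}, there are elements $g_1,\dots,g_r\in\pi_1(S)$ and a constant $c$ such that
\[
|\beta|\le c\max_m\lambda(g_m\beta)+c\qquad\text{for all }\beta\in\pi_1(S).
\]
The word lengths $|\rho(g_m\beta)|$ and $|\rho(\beta)|$ differ by a bounded amount. Hence $\rho$ is a quasi-isometric embedding. Proposition \ref{pA} and Theorem \ref{known}(1) now show that its image is convex cocompact.
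\end{proof}

\section{The proof of Theorem \ref{main}}

In this section we construct $E$ and count the fiberings of its covers.

\begin{proof}[Proof of Theorem \ref{main}]
Apply Lemma \ref{branch} to $(M',\Sigma)$. We take local degree $2$ along every component except $G$, and local degree $2$ or $3$ along $G$. By Theorem \ref{cc}, the resulting branched cover has word hyperbolic fundamental group. The normal bundle of $G$ is isomorphic to $TS$, so $[G]^2=\pm2$. By Lemma \ref{branch}(4), at least one of the two choices gives nonzero signature, and we fix such a choice.

Next choose a nonzero homomorphism $\xi:V\to\Z/2$. Let $M''\to M'$ be the double cover defined by $\xi\circ((p_{xy})_*-p_*)$. The piece $X'$ has two lifts to $M''$. Each $Z_v$ has a connected preimage with two necks. So the dual graph of the pieces of $M''$ is the complete bipartite graph $K_{2,16}$.

Choose a surjection $\pi_1(M'')\to\Z$ that factors through the fundamental group of this graph. Let $M''_m$ be the associated $m$-fold cyclic cover. It has exactly $m$ pieces over $Z_0$.

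Let $E$ be a component of the pullback of the branched cover to $M''$. It is a finite unbranched cover of the manifold chosen above. So $\pi_1(E)$ is word hyperbolic and $\sign(E)\ne0$. The image of $\pi_1(E)$ in $\Z$ is $d\Z$ for some $d\ge1$. Let $E_n\to E$ be the $n$-fold cyclic cover corresponding to $dn\Z$. Then $E_n$ is a branched cover of $M''_{dn}$, branched along the preimage of $\Sigma$.

Choose $x$ or $y$ on each of the $dn$ pieces of $M''_{dn}$ over $Z_0$, and choose $x$ on all the other pieces. This gives $2^{dn}$ submersions $q:M''_{dn}\to S$. By Lemma \ref{tilt}, we can compose each $q$ with a diffeomorphism isotopic to the identity so that it becomes a local diffeomorphism on the branch surface. By Lemma \ref{branch}(2), the kernel of $q_*:\pi_1(E_n)\to\pi_1(S)$ is then the fiber group of a fibering of $E_n$.

Let $q\neq q'$ be two of these maps. On some piece they differ, say with $q=x$ and $q'=y$. Choose a loop in a fiber of $x:Z_0\to S$ that avoids $\Sigma$ and whose image under $y$ is essential. Some power of it lifts to the given piece, and a further power lifts to $E_n$. The resulting element of $\pi_1(E_n)$ lies in $\ker q_*$, and none of its nonzero powers lies in $\ker q'_*$. So the two fiber groups are not commensurable, and $\SFib(E_n)\ge2^{dn}\ge2^n$.
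\end{proof}

Salter \cite{Salter} obtained fibers of different genus for his examples. In our setting this follows from Theorem \ref{main} by passing to one more cover.

\begin{proof}[Proof of Corollary \ref{genus}]
Choose $n$ with $2^n\ge N$, and take $N$ of the fiberings $F_k\to E_n\to S_k$ constructed above. For $k\ne l$, the image of $\pi_1(F_k)$ in $\pi_1(S_l)$ is a nontrivial, finitely generated normal subgroup. So it has finite index.

Choose distinct primes $r_1,\dots,r_N$ that divide none of these indices, and such that the numbers $r_k\chi(S_k)$ are distinct. Choose surjections $\pi_1(S_k)\to\Z/r_k$. Let $E'$ be the cover of $E_n$ defined by the resulting surjection $\pi_1(E_n)\to\prod_k\Z/r_k$.

The image of $\pi_1(F_k)$ in this product is $\prod_{l\ne k}\Z/r_l$. So the $k$th fibering lifts to a fibering of $E'$ whose base has Euler characteristic $r_k\chi(S_k)$. Its fiber has Euler characteristic $\chi(E')/(r_k\chi(S_k))$, and these $N$ numbers are distinct.
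\end{proof}

\end{document}
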